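\documentclass[12pt]{amsproc}
\usepackage{amssymb,latexsym}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\D{{\mathcal D}}
\def\K{{\mathcal K}}
\def\U{{\mathcal U}}
\def\W{{\mathcal W}}
\def\Y{{\mathcal Y}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\mass}{mass}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Integrable single wavelets]
{Integrable single wavelets, fractal filters, and the decay that forces a multiresolution analysis}
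\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast an orthonormal wavelet can decay without coming from a multiresolution analysis (MRA), for every expansive integer dilation of $\R^d$. If $\omega$ is a concave weight with $\int_1^\infty\omega(t)t^{-2}dt<\infty$, then every wavelet is an $L^2$ limit of wavelets with $e^{\omega(|x|)}\psi\in L^p$ for all $1\le p<2$. In particular, integrable single wavelets with $C^\infty$ Fourier transform exist in every dimension. They are built from Cantor set filters. If the integral diverges, the same decay forces an MRA. For $p=2$ the threshold is much lower. A finite first moment of $|\psi|^2$ forces an MRA, with no smoothness assumption, both on $\R^d$ and on inflated fractal sets, and on $\R^d$ no lower moment does.
\end{abstract}

\maketitle

\section{Introduction}
Fix a $d\times d$ integer matrix $A$ whose eigenvalues have modulus greater than $1$, and put $N=|\det A|$. A wavelet with $L$ generators is a tuple $\psi=(\psi_1,\dots,\psi_L)$ whose integer translates, dilated by all powers of $A$, form an orthonormal basis of $L^2(\R^d)$. A multiresolution analysis (MRA) with $r$ scaling functions produces wavelets with $r(N-1)$ generators. Single wavelets, those with $L=1$, nevertheless exist for every $A$. Dai, Larson and Speegle \cite{dls} found minimally supported frequency (MSF) examples, whose Fourier transforms are characteristic functions and which are therefore not integrable. Lemari\'e-Rieusset \cite{lem1}, \cite{lem2} and Auscher \cite{aus} proved that a wavelet which is well localized in both space and frequency must come from an MRA. For dilation by $2$ on the line, it is enough that $|\widehat\psi|$ be continuous and $O(|\xi|^{-1/2-\epsilon})$ \cite[Chapter 7]{hw}.

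Generalized filters have been used to approach this barrier from the other side. Baggett, Courter and Merrill \cite{bcm} built a non-MRA wavelet whose Fourier transform is smooth on an arbitrarily large interval. Baggett, Jorgensen, Merrill and Packer \cite{bjmp} obtained a $C^r$ example with $C^\infty$ Fourier transform, but it generates a Parseval frame and not a basis. We know of no earlier example of an integrable non-MRA orthonormal wavelet. Our starting point is the paper \cite{bmpr} of Baggett, Merrill, Packer and Ramsay. Using measures on solenoids, they showed that the MSF route to single wavelets is closed on the inflated fractal sets of Dutkay and Jorgensen \cite{dj}, and they asked about single wavelets of other kinds. We study here how well a single wavelet, or any non-MRA wavelet, can be localized. The filter products that define the solenoid measures turn out to be the main tool.

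In Section \ref{rigid} we prove that
$$\int |x|\,|\psi(x)|^2<\infty$$
forces an MRA, so that $N-1$ divides $L$. No decay of $\widehat\psi$ is assumed, and the proof applies to inflated fractal sets as well as to $\R^d$. We also observe that on $\R^d$ an MRA is forced by $e^{\omega(|x|)}\psi\in L^p$ whenever the weight $\omega$ satisfies $\int_1^\infty\omega(t)t^{-2}dt=\infty$.

The remaining three sections show that both conditions are sharp on $\R^d$, for every $A$ and $L$. In Section \ref{sections} we regard a wavelet as an orthonormal basis of an $\ell^2$ space, and we approximate an arbitrary wavelet by smooth Parseval wavelets for which the missing basis vectors are known. Section \ref{cantor} contains the main result, Theorem \ref{main}: if $\int_1^\infty\omega(t)t^{-2}dt<\infty$, the wavelets with $e^{\omega(|x|)}\psi\in L^p$ for all $1\le p<2$ are dense among all wavelets. For instance, there is a single wavelet for dilation by $2$ in $\R^d$ with $\int e^{\sqrt{|x|}}|\psi|<\infty$. The proof supplies the missing basis vectors by means of products of Cantor set filters, which have norm $1$ in $L^2$ but very small norm in $L^p$ for $p<2$. In Section \ref{further} we prove that the wavelets with $\int|x|^s|\psi|^2<\infty$ for all $0\le s<1$ are dense, and so are those for which $\psi$ and $\widehat\psi$ are both $C^\infty$.

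Several ideas come from earlier work. The rotations in Section \ref{sections} are related to the operator interpolation of Dai and Larson \cite{dl}. Completing a Parseval wavelet inside a larger representation is the subject of \cite{dhps}; here the completion takes place within $L^2(\R^d)$. The use of Baire category, and of perturbations that are large in $L^2$ and small in $L^p$, is modeled on convex integration in fluid mechanics \cite{ds}, \cite{bv}. The first moment also appears as the threshold in a Balian--Low theorem for shift-invariant spaces due to Hardin, Northington and Powell \cite{hnp}.

\section{Decay conditions that force a multiresolution analysis on $\R^d$ and on inflated fractal sets}
\label{rigid}

We use the spaces of \cite[Section 2]{bmpr}, without requiring $A$ to be diagonal. Thus $\mu$ is a $\sigma$-finite Borel measure on $\R^d$ that is invariant under $\Z^d$ and satisfies $\mu(AS)=K\mu(S)$ for a constant $K>0$. Lebesgue measure is one example, and Hausdorff measure on the inflated Cantor set is another. The operators
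$$Df(x)=\sqrt Kf(Ax),\qquad T_kf(x)=f(x-k),\qquad \Lambda_tf(x)=e^{2\pi it\cdot x}f(x),$$
where $k\in\Z^d$ and $t\in\R^d$, are unitary on $L^2(\mu)$. If $B$ is the transpose of $A$, then $T_kD=DT_{Ak}$ and $D\Lambda_t=\Lambda_{Bt}D$. We treat tuples as $\C^L$-valued functions, so that $|\psi|^2=\sum_l|\psi_l|^2$, and we write $\T^d=\R^d/\Z^d$.

Let $\psi$ be a wavelet in $L^2(\mu)$, which means that $\{D^iT_k\psi_l\}$ is an orthonormal basis. Let $V_j$ be the closed span of the basis vectors with $i<j$, and let $P_j$ be the projection onto it. For $j\ge0$ the space $V_j^\perp$ is invariant under all $T_k$, so $P_j$ commutes with them. Put $Y=[1,2)^d$. The map sending $f$ to $\sum_kf(x+k)e^{-2\pi i\xi\cdot k}$ identifies $L^2(\mu)$ with $L^2(\T^d,L^2(Y,\mu))$, and an operator $S$ commuting with translations becomes a field of operators $S(\xi)$.

\begin{definition}
The \emph{multiplicity function} of $\psi$ \cite{bmm} is $M(\xi)=\rank P_0(\xi)$. We call $\psi$ an \emph{MRA wavelet} if $V_0$ has an orthonormal basis consisting of the integer translates of finitely many functions. Equivalently, $M$ is almost everywhere equal to a finite constant.
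\end{definition}

\begin{lemma}
\label{trace}
For every wavelet $\psi$ in $L^2(\mu)$ we have $\int_{\T^d}M=L/(N-1)$, and for $t\in\R^d$,
$$G(t):=\int_{\T^d}|M(\xi-t)-M(\xi)|\,d\xi\;\le\;2\sum_{j\ge1}N^{-j}\|(1-P_j)\Lambda_{B^jt}\psi\|^2 .$$
\end{lemma}
\begin{proof}
For a positive operator $S$ commuting with translations, put
$$\tr S=\Tr(\chi_YS\chi_Y)=\int_{\T^d}\Tr S(\xi)\,d\xi .$$
The measure $E\mapsto\Tr(\chi_ES\chi_E)$ is $\Z^d$-invariant, and the integer translates of $AY$ cover each point exactly $N$ times. Hence $\tr(DSD^{-1})=N\tr S$.

As in \cite{css}, we make use of the fact that $Y$ is bounded away from the origin. This implies that the sets $A^{-j}Y-k$, for $j\ge1$ and $k\in\Z^d$, have bounded overlap. Therefore
$$\int_{\T^d} M=\tr P_0=\sum_{j\ge1}\sum_k\int_{A^{-j}Y-k}|\psi|^2d\mu<\infty.$$
Since $N\tr P_0=\tr P_1=\tr P_0+L$, the first assertion follows.

Let $S_j=(1-P_j)\Lambda_{B^jt}$ and $\alpha_j=\tr(S_jP_0S_j^*)$ for $j\ge0$. The projection $\Lambda_tP_0\Lambda_t^*$ commutes with translations, and its fiber at $\xi$ has rank $M(\xi-t)$. Applying this with $B^jt$ in place of $t$ shows that $\alpha_j\le\int M$. Since $DS_jD^{-1}=S_{j+1}$, and $S_{j+1}$ commutes with each $T_k$ up to a unimodular scalar,
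\begin{align*}
N\alpha_j=\tr(S_{j+1}P_1S_{j+1}^*)&=\alpha_{j+1}+\sum_k\|\chi_YS_{j+1}T_k\psi\|^2\\
&=\alpha_{j+1}+\|S_{j+1}\psi\|^2 .
\end{align*}
Thus $\alpha_0=\sum_{j\ge1}N^{-j}\|S_j\psi\|^2$.

For projections $P,P'$ of finite rank,
$$\Tr((1-P)P'(1-P))=\Tr P'-\Tr(PP'P)\ge\rank P'-\rank P.$$
So $\alpha_0\ge\int(M(\xi-t)-M(\xi))_+\,d\xi=G(t)/2$.
\end{proof}

\begin{theorem}
\label{moment}
Every wavelet $\psi$ in $L^2(\mu)$ with $\int|x|\,|\psi|^2d\mu<\infty$ is an MRA wavelet. In particular, $N-1$ divides $L$.
\end{theorem}
\begin{proof}
Put $f(t)=\|(\Lambda_t-1)\psi\|^2$ and $f_j(t)=\|(1-P_j)\Lambda_t\psi\|^2$. For $j\ge1$ we have $P_j\psi=\psi$, so $f_j\le f$. Also $f_j\to0$ pointwise as $j\to\infty$. The function $G$ is continuous, even and subadditive. It therefore vanishes on each line through $0$ along which $\liminf_{t\to0}G(t)/|t|=0$. We show that this holds on every line through $0$. Then $M$ is constant, and its value is $L/(N-1)$.

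Suppose $d\ge2$. The inequality $|e^{iy}-1|^2\le2|y|$ and dominated convergence show that $f(t)/|t|$ is bounded and tends to $0$ with $t$. The spectral radius of $B$ is less than $N$, so $\sum_jN^{-j}\|B^j\|<\infty$. Lemma \ref{trace} now gives $G(t)=o(|t|)$.

Suppose $d=1$, so that $B=\pm N$. Then $\int_\R f(t)t^{-2}dt=4\pi^2\int|x||\psi|^2d\mu$ is finite. With $I_i=\{N^i\le|t|<N^{i+1}\}$, Lemma \ref{trace} and a change of variables give
$$\int_{I_{-n}}\frac{G(t)}{t^2}\,dt\le2\sum_{j\ge1}\int_{I_{j-n}}\frac{f_j(t)}{t^2}\,dt=2\sum_{i>-n}\int_{I_i}\frac{f_{i+n}(t)}{t^2}\,dt .$$
The right side tends to $0$ as $n\to\infty$, by dominated convergence. Since $\int_{I_{-n}}dt/|t|=2\log N$, we obtain $\liminf_{t\to0}G(t)/|t|=0$.
\end{proof}

\begin{example}
On the inflated Cantor set of \cite{dj}, where $N=3$, a wavelet with finite first moment has an even number of generators. On the inflated Sierpinski gasket considered in \cite{bmpr}, where $N=4$, the number of its generators is divisible by $3$.
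\end{example}

For the rest of the paper $\mu$ is Lebesgue measure, $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$, and $\check f$ denotes the inverse transform. By a \emph{weight} we mean a continuous concave function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$ and $\omega(t)/\log t\to\infty$ as $t\to\infty$. A weight is increasing and subadditive, and $\omega(Ct)\le C\omega(t)$ for $C\ge1$.

We recall a theorem of Beurling \cite[Chapter VII.B]{koo}. If a finite complex measure $\nu$ on $\R$ satisfies $\int_1^\infty t^{-2}\log|\nu|([t,\infty))\,dt=-\infty$, and $\widehat\nu$ vanishes on a set of positive measure, then $\nu=0$.

\begin{proposition}
\label{quasi}
Let $\omega$ be a weight with $\int_1^\infty\omega(t)t^{-2}dt=\infty$. If a wavelet $\psi$ satisfies $e^{\omega(|x|)}\psi\in L^p$ for some $1\le p\le\infty$, then it is an MRA wavelet.
\end{proposition}
\begin{proof}
Consider the algebra of all $\widehat f$ such that $e^{c\omega(|x|)}f\in L^1$ for some $c>0$. It contains each $\widehat\psi_l$ and is invariant under affine changes of variable. By Beurling's theorem, a member that vanishes on a subset of positive length of a line vanishes on the whole line. Polar coordinates about an arbitrary point then show that a nonzero member is nonzero almost everywhere.

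The space $V_0$ is the translation-invariant subspace generated by the $D^{-j}\psi_l$ with $j\ge1$. Hence $M(\xi)$ is the rank of the matrix $(\widehat\psi_l(B^j(\xi+k)))$, whose rows are indexed by $(j,l)$ and whose columns are indexed by $k$. Every minor of this matrix lies in the algebra, so the rank is constant almost everywhere. It is finite by Lemma \ref{trace}.
\end{proof}

\section{Wavelets as orthonormal bases along the winding line, and their approximation by smooth Parseval wavelets}
\label{sections}

Fix $L$, and let $\W$ be the set of wavelets with $L$ generators in $L^2(\R^d)$, with the $L^2$ metric. A tuple $\psi$ is a \emph{Parseval wavelet} if $\{D^jT_k\psi_l\}$ is a Parseval frame. In that case $\|\psi\|_2^2\le L$, with equality exactly when $\psi\in\W$.

Fix also a weight $\omega$ with $\int_1^\infty\omega(t)t^{-2}dt<\infty$. Let $\D$ be the space of compactly supported continuous functions $f$ such that $e^{\lambda\omega(|x|)}\check f(x)$ is bounded for every $\lambda>0$. This is a subalgebra of $C_c^\infty(\R^d)$, invariant under affine changes of variable. Expansion in power series shows that $\sin f$ and $\cos f-1$ belong to $\D$ when $f$ does. By another theorem of Beurling \cite[Section 1.3]{bjo}, given a compact set and a neighborhood of it, $\D$ contains a function with values in $[0,1]$ that equals $1$ on the set and is supported in the neighborhood. Let $\Y$ be the Fr\'echet space of tuples $\psi$ for which all the norms $\|e^{\omega(|x|)}\psi\|_p$, $1\le p<2$, are finite.

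Write $[\xi]$ for the class of $\xi$ in $\T^d$, and put $\beta[\xi]=[B\xi]$. Let $\Gamma$ be the group of affine maps generated by $B$ and the integer translations. It is a generalized Baumslag--Solitar group. All pointwise statements below are understood to hold after removing a $\Gamma$-invariant null set containing $\Q^d$ from $\R^d$, and removing its image from $\T^d$. Since $\Gamma$ is countable, every null set lies in such a set.

Let $\K=\ell^2(\T^d,\C^L)$, formed with counting measure. We write $u\delta_z$ for the vector with value $u$ at $z$ and $0$ elsewhere, and $u_1,\dots,u_L$ for the standard basis of $\C^L$. For $\xi\notin\Q^d$ the points $[B^j\xi]$, $j\in\Z$, are distinct. Those with $j\le0$ are the coordinates of a point on the winding line in the solenoid of \cite{bmpr}. The \emph{columns} of a tuple $\psi$ are
$$v_\psi(\xi)=\sum_{j\in\Z}\widehat\psi(B^j\xi)\,\delta_{[B^j\xi]}.$$
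Since $v_\psi(B\xi)=v_\psi(\xi)$, we count one column for each $B$-orbit.

\begin{lemma}
\label{columns}
A tuple $\psi$ in $L^2(\R^d)$ is a Parseval wavelet if and only if its columns are orthonormal in $\K$.
\end{lemma}
\begin{proof}
By \cite{bow}, $\psi$ is a Parseval wavelet if and only if, almost everywhere,
$$\sum_{j\in\Z}|\widehat\psi(B^j\xi)|^2=1\quad\text{and}\quad\sum_{j\ge0}\langle\widehat\psi(B^j\xi),\widehat\psi(B^j(\xi+k))\rangle=0$$
for all $k\in\Z^d\setminus B\Z^d$. The first sum is $\|v_\psi(\xi)\|^2$. If two distinct $B$-orbits have images in $\T^d$ that meet, they have representatives $\xi$ and $\xi+k$ with $k\in\Z^d\setminus B\Z^d$. As $\xi\notin\Q^d$, the equality $[B^i\xi]=[B^j(\xi+k)]$ holds exactly when $i=j\ge0$. So the second sum is the inner product of the two columns.
\end{proof}

Call a set \emph{elementary} if it is a finite union of bounded convex polytopes. We ignore their boundaries, so elementary sets may be taken to be open, and differences of elementary sets are elementary.

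\begin{definition}
A \emph{section} over a bounded Borel set $E\subset\R^d$ is a function
$$a(\xi)=\sum_{j=0}^Ja_j(\xi)\,\delta_{[B^j\xi]}\in\K,\qquad\xi\in E,$$
with finitely many bounded Borel coefficients $a_j:E\to\C^L$. It is \emph{smooth} if $E$ is elementary and each $a_j$ is the restriction of a member of $\D^L$. Extending the coefficients by zero off $E$, we put
$$\mass(a)=\sum_jN^j\int_E|a_j|^2,\qquad F_a(\zeta)=\sum_ja_j(B^{-j}\zeta).$$
\end{definition}

If the dilates $B^jE$ are disjoint, then $\|F_a\|_2^2=\mass(a)$. In that case the tuple with Fourier transform $F_a$ has columns $a(\xi)$ for $\xi\in E$, and its other columns vanish.

A family of sections is \emph{orthonormal} if the vectors $a(\xi)$, indexed by the members $a$ and the points $\xi$ of their domains, are orthonormal. We allow the columns of a tuple $\psi$ to be part of such a family, and we assign them the mass $\|\psi\|_2^2$. If $P$ is the projection onto the closed span of an orthonormal family, a change of variables shows that its total mass is $\int_{\T^d}\sum_l\|P(u_l\delta_z)\|^2dz$. So the total mass increases with the span, and it equals $L$ for a basis.

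Three operations preserve smoothness, orthonormality and span. We may \emph{cut} a section into its restrictions to elementary pieces. We may \emph{rotate} two sections over the same set through an angle $\theta(\xi)$, where $\theta\in\D$ is real. Finally, let $\Gamma_+$ consist of the maps $\gamma\xi=B^{-r}(\xi+k)$ with $k\in\Z^d$ and with \emph{order} $r\ge1$. Since $[B^{j+r}\gamma\xi]=[B^j\xi]$ for $j\ge0$, the function $a\circ\gamma^{-1}$ is a section over $\gamma E$. We say that $a$ has been \emph{pulled back} by $\gamma$. Note that
\begin{equation}
\label{pull}
F_{a\circ\gamma^{-1}}(\zeta)=\sum_ja_j(B^{-j}\zeta-k).
\end{equation}
Any bounded set is mapped into any given nonempty open set by some $\gamma$ of each sufficiently large order. In particular, finitely many smooth sections can be pulled back to sets with disjoint closures inside any cube, where they merge into a single smooth section.

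\begin{definition}
\label{admissible}
A tuple $\psi\in\Y\cap L^2$ is \emph{admissible} if
\begin{enumerate}
\item its columns, together with finitely many smooth sections, called \emph{complementary}, form an orthonormal basis of $\K$;
\item $v_\psi$ is a smooth section over some open cube $U$ whose dilates are disjoint and whose closure does not contain $0$.
\end{enumerate}
\end{definition}

An admissible tuple is a Parseval wavelet, and its complementary sections have total mass $L-\|\psi\|_2^2$. Our next aim is to approximate every wavelet by admissible tuples.

Put $I=(-\frac12,\frac12)^d$. Since $B^{-1}$ is a strict contraction in a suitable norm, there is an open convex polytope $\Omega\ni0$ with $\overline\Omega\subset B\Omega\subset I$. We may replace $\Omega$ by $B^{-r}\Omega$ for any $r\ge0$. The set $\Delta=B\Omega\setminus\Omega$ meets every nonzero $B$-orbit exactly once.

\begin{lemma}
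\label{steps}
Let $\psi\in\W$ and $\eta>0$. One can choose $\Omega$ with $|B\Omega|<\eta$, and a finite family of smooth sections forming an orthonormal basis of $\K$, so that
\begin{enumerate}
\item one member is the section $u_1\delta_{[\xi]}$ over $B\Omega$;
\item certain other members $a^i$ have disjoint domains in $\Delta$, and $F=\sum_iF_{a^i}$ satisfies $\|F-\widehat\psi\|_2<\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
We begin with the generalized filters of $\psi$, as in \cite{bcm}. Choose measurably an orthonormal basis for each fiber of $\widehat V_0$. The fiber at $[\xi]$ is a subspace of $\ell^2(\xi+\Z^d)$ of dimension $M(\xi)$. Let $\phi(\xi)\in\C^{M(\xi)}$ list the values of its basis vectors at $\xi$, so that $|\phi|\le1$.

The fiber of $\widehat V_1$ at $z$ has one orthonormal basis coming from $V_1=DV_0$, and another coming from the translates of $\psi$ together with $V_0$. The change of basis is a unitary map
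$$\U(z):\bigoplus_{\beta w=z}\C^{M(w)}\longrightarrow\C^L\oplus\C^{M(z)}$$
which satisfies
\begin{equation}
\label{filter}
\U([B\xi])\,\phi(\xi)=(\widehat\psi(B\xi),\phi(B\xi)).
\end{equation}
Here $\phi(\xi)$ is placed in the summand $w=[\xi]$. We order the preimages of $z$ by a fixed list of representatives of $\Z^d/B\Z^d$. It follows from \eqref{filter} that $|\phi(\xi)|^2\ge\sum_{j\ge1}|\widehat\psi(B^j\xi)|^2$. Hence $|\phi(B^{-n}\zeta)|\to1$ as $n\to\infty$.

Identify $\T^d$ with $I$. A step function will mean one that takes finitely many values, each on an elementary set. Let $C$ be the image of $B\Omega$ in $\T^d$, and let $t(z)$ be the least $n\ge0$ with $\beta^nz\in C$. It is finite almost everywhere, because $\beta$ is ergodic. The construction uses the following data, to be chosen at the end:
\begin{itemize}
\item an integer $t_0$, which defines $Z=\{z:1\le t(z)\le t_0\}$;
\item a step function $M'$ with nonnegative integer values, for which we put $b(z)=|\sum_{\beta w=z}M'(w)-M'(z)-L|$;
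\item a step function $\U'$ on $\{b=0\}$ whose values are unitary maps from $\bigoplus_{\beta w=z}\C^{M'(w)}$ to $\C^L\oplus\C^{M'(z)}$;
\item a step function $y$ on $\Delta\cap\{M'\ge1\}$ whose value at $\xi$ is a unit vector in $\C^{M'(\xi)}$.
\end{itemize}

To each $z\in Z\cup\beta^{-1}Z$ we assign a list $\mathbf s(z)$ of at most $M'(z)$ orthonormal vectors, supported on $\{\beta^jz:j\ge1\}$. Let $\sigma(z)$ be $M'(z)$ minus the length of this list. If $t(z)=1$, the list is empty. We then treat the points $z\in Z$ in order of increasing $t(z)$, first adding $u_1\delta_z,\dots,u_L\delta_z$ to the front of $\mathbf s(z)$.
\begin{itemize}
\item If $b(z)=\sigma(z)=0$, the enlarged list is an isometry from $\C^L\oplus\C^{M'(z)}$ into $\K$. We compose it with $\U'(z)$, and let $\mathbf s(w)$ be the restriction to $\C^{M'(w)}$.
\item Otherwise we hand the vectors to the preimages $w$ in order, giving each as many as possible up to $M'(w)$, and set aside any that remain.
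\end{itemize}
Each step replaces an orthonormal set by one with the same span. At the end, the vectors set aside, the lists $\mathbf s(w)$ for $w\in\beta^{-1}Z\setminus Z$, and the vectors $u_l\delta_z$ for $z\notin Z$ form an orthonormal basis of $\K$. This basis consists of finitely many sections with constant coefficients over elementary sets. It satisfies (1), since $C\cap Z=\emptyset$.

For each $\xi\in\Delta$ with $[B\xi]\in Z$, $\sigma(\xi)=0$ and $M'(\xi)\ge1$, change basis within the list $\mathbf s(\xi)$ so that its first vector is $\mathbf s(\xi)y(\xi)$. These first vectors make up the sections $a^i$.

We next show that $\sigma$ is usually zero. For $z\in Z$ the construction gives $\sum_{\beta w=z}\sigma(w)\le\sigma(z)+b(z)$. Since $Z\subset\beta^{-1}C\cup\beta^{-1}Z$, we obtain
$$\int_Z\sigma\le\int_{\beta^{-1}C}M'+\frac1N\int_Z(\sigma+b).$$
The unitarity of $\U$ gives $\sum_{\beta w=z}M(w)=M(z)+L$, so that $\int b\le(N+1)\|M'-M\|_1$. Therefore
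\begin{equation}
\label{short}
\int_Z\sigma\le2\int_{\beta^{-1}C}M+(N+3)\|M'-M\|_1 .
\end{equation}

Now let $\zeta=B^n\xi$ with $\xi\in\Delta$, and put $z_i=[B^i\xi]$. Suppose that
\begin{equation}
\label{good}
n\ge1,\quad M'(z_0)\ge1,\quad z_1,\dots,z_n\in Z\cap\{b=0\},\quad\sigma(z_n)=0 .
\end{equation}
Descending from $z_n$, we find that $\sigma(z_i)=0$ for $0\le i\le n$. So $F(\zeta)$ is computed from $y_0=y(\xi)$ by the recursion
\begin{equation}
\label{recursion}
\U'(z_i)\,y_{i-1}=(F(B^i\xi),y_i),\qquad1\le i\le n .
\end{equation}

It remains to choose the data. Let $\zeta$ range over a fixed ball, and let ``most $\zeta$'' mean all outside a set of arbitrarily small prescribed measure.

First shrink $\Omega$. For fixed $\zeta$ we then have $n\to\infty$ and $|\phi(\xi)|\to1$. Eventually none of $z_1,\dots,z_n$ lies in $C$. Indeed, $B^i\xi\notin B\Omega$ for $i\ge1$, and the finitely many points $B^{-j}\zeta$, $j\ge0$, outside $I$ are not in $\Z^d$. Also $|\beta^{-1}C|=|C|\to0$, so the first term on the right of \eqref{short} tends to $0$. Once $\Omega$ is fixed, $n$ is bounded above on the ball.

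Next take $t_0$ so large that $z_1,\dots,z_n\in Z$ for most $\zeta$. Finally take $M'$ close to $M$ in $L^1$, and take $\U'$ and $y$ close in measure to $\U$ and $\phi/|\phi|$ on the sets where these are defined and have matching sizes.

By \eqref{short}, condition \eqref{good} now holds for most $\zeta$. A comparison of \eqref{recursion} with \eqref{filter} shows that, for most $\zeta$, the value $F(\zeta)$ is close to $\widehat\psi(\zeta)/|\phi(\xi)|$, and hence to $\widehat\psi(\zeta)$. We thus obtain a sequence of functions $F$ converging to $\widehat\psi$ locally in measure. Since $\|F\|_2^2\le L=\|\widehat\psi\|_2^2$, the convergence takes place in $L^2$.
\end{proof}

\begin{proposition}
\label{approx}
There exist admissible tuples $\psi^0$ with $\widehat{\psi^0}\in\D^L$, and every $\psi\in\W$ is an $L^2$ limit of such tuples.
\end{proposition}
\begin{proof}
Start with the family of Lemma \ref{steps}. (For existence alone, start with the sections $u_l\delta_{[\xi]}$ over $I$, and no $a^i$.) Put $\Delta_0=B^{-1}\Delta$. From the section $u_1\delta_{[\xi]}$ cut the pieces over $\Delta_0$ and $\Delta$, and pull the second back by $B^{-1}$. Choose a real $\theta\in\D$, supported in $\Omega$ and equal to $\pi/2$ on $B^{-1}\overline\Omega$. Rotating the two pieces gives two smooth sections over $\Delta_0$, one of which is
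$$v(\xi)=\cos\theta(\xi)\,u_1\delta_{[\xi]}+\sin\theta(\xi)\,u_1\delta_{[B\xi]}.$$
Then $F_v(\zeta)=\cos\theta(\zeta)\sin\theta(B^{-1}\zeta)\,u_1$ lies in $\D^L$, and $\|F_v\|_2^2\le|B\Omega|$.

Pull the $a^i$ back by $B^{-1}$ to disjoint open sets $E_i\subset\Delta_0$. This does not change $F_{a^i}$. Rotate $v$ with $a^i$ through an angle $\theta_i\in\D$ supported in $E_i$. The new first section over $\Delta_0$ consists of the columns of the tuple $\psi^0$ given by
$$\widehat{\psi^0}=F_v+\sum_i\big(F_{(\cos\theta_i-1)v}+F_{(\sin\theta_i)a^i}\big)\in\D^L .$$
So $\psi^0$ is admissible. Moreover,
$$\|\widehat{\psi^0}-F\|_2\le\|F_v\|_2+\sum_i\|F_{(1-\sin\theta_i)a^i}\|_2 .$$
The last sum is small if $\theta_i=\pi/2$ on a large enough compact subset of $E_i$.
\end{proof}

\section{Finding integrable wavelets by means of Cantor set filters}
\label{cantor}

Let $r\ge1$, and let $k_1,k_2\in\Z^d$ satisfy
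\begin{equation}
\label{digits}
0<\|B^{-r}(k_1-k_2)\|_\infty<\tfrac12 .
\end{equation}
Define functions on $\T^d$ by
$$m_\pm(x)=\frac{e^{2\pi ik_1\cdot x}\pm e^{2\pi ik_2\cdot x}}{\sqrt2},\qquad\Pi_n(x)=\prod_{j=0}^{n-1}m_+(A^{rj}x).$$
Thus $m_+$ is the filter of a Cantor set with two digits, and $|\Pi_n|^2$ is the density of the $n$th marginal of the corresponding solenoid measure in \cite[Proposition 2.1]{bmpr}. We need to know that these densities concentrate.

\begin{lemma}
\label{riesz}
We have $\|\Pi_n\|_{L^2(\T^d)}=1$. For each $1\le p<2$ there is $\kappa<1$ such that $\|\Pi_n\|_{L^p(\T^d)}\le\kappa^n$ for all $n$.
\end{lemma}
\begin{proof}
We have $\Pi_{n+1}(x)=m_+(x)\Pi_n(A^rx)$. The second factor is invariant under translation by $A^{-r}\Z^d$, so in $\int|\Pi_{n+1}|^p$ we may replace $|m_+|^p$ by its average over these translations. By \eqref{digits}, the element $B^{-r}(k_1-k_2)$ of $\T^d$ has order $q\ge3$, and the average is
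$$\frac1q\sum_{j=0}^{q-1}\Big(1+\cos2\pi\big((k_1-k_2)\cdot x+j/q\big)\Big)^{p/2}.$$
It equals $1$ for $p=2$. The $q$ cosines are never all equal, so for $p<2$ strict concavity and compactness show that its maximum is less than $1$.
\end{proof}

The next result is the central step of the paper.

\begin{proposition}
\label{key}
Let $\psi$ be admissible and let $\eta>0$. There are admissible tuples $\psi^\epsilon$, $0<\epsilon<1$, such that $\|\psi^\epsilon\|_2^2>L-\eta$ for all $\epsilon$, and $\psi^\epsilon\to\psi$ in $\Y$ as $\epsilon\to0$.
\end{proposition}
\begin{proof}
Write $v=v_\psi$, and let $U$ be as in Definition \ref{admissible}. We may assume that there is a complementary section $a$ with nonempty open domain, since otherwise $\psi^\epsilon=\psi$ will do.

\emph{Arranging the sections.} Choose a small cube $E$ and $\gamma\in\Gamma_+$ so that $E$ and $\gamma E$ are disjoint subsets of the domain of $a$. Then $(a|_E)\circ\gamma^{-1}$ and $a|_{\gamma E}$ are two sections over $\gamma E$. Pull both back to sections $a^1,a^2$ over an open set $U'\subset U$. If $E$ is small, each has mass less than $\eta/4$.

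Pull back everything else in the complementary family, and merge it into one smooth section $a^3$ over an open elementary set $Q\subset U'$. We place $Q$ in so small a cube that $\mass(v|_Q)<\eta/4$ and $U\setminus\overline Q\ne\emptyset$.

Choose a compact set $Q_0\subset Q$ with $\mass(a^3|_{Q\setminus Q_0})<\eta/4$, and a closed cube $Q_*\subset Q\setminus Q_0$ of side less than $1/2$. Choose $\gamma_i\xi=B^{-r}(\xi+k_i)$, $i=1,2$, so that $\gamma_1Q$ and $\gamma_2Q$ are disjoint subsets of $Q_*$. Then \eqref{digits} holds, and $2N^{-r}<1$. Put $Q_1=Q\setminus(\gamma_1Q\cup\gamma_2Q)$. Take a real $\theta\in\D$ that is supported in $Q$ and equals $\pi/2$ on $Q_0\cup Q_*$. None of these choices depends on $\epsilon$.

\emph{A unitary operator.} On $\ell^2(Q)$ define isometries with orthogonal ranges by $S_i\delta_\xi=\delta_{\gamma_i\xi}$, and let $S_\pm=(S_1\pm S_2)/\sqrt2$. With $\rho=\sqrt{1-\epsilon^2}$, put
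$$\Phi=\epsilon(1-\rho S_+)^{-1},\qquad\Theta=(\rho-S_+)(1-\rho S_+)^{-1}=\rho-\epsilon\Phi S_+ .$$
The operator $\Theta$ is an isometry, because $(\rho-S_+)^*(\rho-S_+)=(1-\rho S_+)^*(1-\rho S_+)$. The operator $\Phi=\epsilon\sum_n\rho^nS_+^n$ is isometric on $\ker S_+^*=S_-\ell^2(Q)\oplus\ell^2(Q_1)$, because the spaces $S_+^n\ker S_+^*$ are mutually orthogonal. The identity
$$(\rho-S_+)(\rho-S_+)^*+\epsilon^2(1-S_+S_+^*)=(1-\rho S_+)(1-\rho S_+)^*$$
shows that the two range projections add up to $1$. Hence
\begin{equation}
\label{unitary}
(\Theta,\ \Phi S_-,\ \Phi):\ \ell^2(Q)\oplus\ell^2(Q)\oplus\ell^2(Q_1)\longrightarrow\ell^2(Q)
\end{equation}
is unitary. Its matrix is real. From $\Phi=\epsilon+\rho\Phi S_+$ we also obtain the following identity between operators on $\ell^2(Q)$, in which $O$ is an orthogonal matrix:
\begin{equation}
\label{O}
(\Theta,\Phi S_-,\Phi)\,O=(1,\Phi S_1,\Phi S_2),\qquad
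O=\frac1{\sqrt2}\begin{pmatrix}\sqrt2\rho&-\epsilon&-\epsilon\\0&1&-1\\\sqrt2\epsilon&\rho&\rho\end{pmatrix}.
\end{equation}

We let these operators act on $\K$-valued functions on $Q$ through their matrices. Thus $S_i$ pulls a section back by $\gamma_i$ and extends it by zero. All the sums that arise are finite almost everywhere, since the images of $Q$ under words of length $n$ in $\gamma_1,\gamma_2$ have total measure $(2N^{-r})^n|Q|$.

\emph{The new basis.} Over $Q$, rotate $v$ and $a^1$ to
$$b^0=\cos\theta\,v-\sin\theta\,a^1,\qquad b^1=\sin\theta\,v+\cos\theta\,a^1,$$
so that $v=\cos\theta\,b^0+\sin\theta\,b^1$. Form the row vectors $\mathbf b=(b^1,a^2,a^3)$ and $\mathbf c=(b^0,a^3\circ\gamma_1,a^3\circ\gamma_2)$, and set
$$(y^1,y^2,y^3)=\sin\theta\,\mathbf b+\cos\theta\,\mathbf c\,O^t,\qquad(q^0,q^1,q^2)=\sin\theta\,\mathbf c-\cos\theta\,\mathbf b\,O .$$
For $\xi\in Q_1$ this is an orthogonal transformation of six orthonormal vectors. For $\xi\in Q\setminus Q_1\subset Q_*$ it changes nothing. Consequently the vectors
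$$y^1(\xi),\ y^2(\xi),\ q^0(\xi),\ q^1(\xi),\ q^2(\xi)\quad(\xi\in Q),\qquad y^3(\xi)\quad(\xi\in Q_1)$$
form an orthonormal basis for the span of $v,a^1,a^2,a^3$ over $Q$. Inspection of the formulas shows that $q^0$ is a smooth section over $Q$, and that $q^i\circ\gamma_i^{-1}$ is a smooth section over $\gamma_iQ$ for $i=1,2$.

Since \eqref{unitary} is unitary, the values on $Q$ of
$$v^\epsilon=\Theta y^1+\Phi S_-y^2+\Phi(\chi_{Q_1}y^3)$$
form an orthonormal basis for the span of the vectors $y^i(\xi)$ just listed. Use \eqref{O}, together with the fact that $\cos\theta=0$ on $Q\setminus Q_1$, to collect the terms of $v^\epsilon$ that come from $\mathbf c$. Their sum is
$$\cos\theta\,b^0+\sum_{i=1}^2\Phi S_i(\cos\theta\;a^3\circ\gamma_i).$$
It follows that
\begin{equation}
\label{change}
v^\epsilon-v=(\Theta-1)(\sin\theta\,b^1)+\Phi S_-(\sin\theta\,a^2)+\Phi(g\,a^3),
\end{equation}
where $g=\sin\theta$ on $Q_1$ and $g\circ\gamma_i=\cos\theta$ on $Q$. Equivalently,
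$$g=\sin\theta\,\cos(\theta\circ\gamma_1^{-1})\cos(\theta\circ\gamma_2^{-1})\in\D .$$
So the three sections $f^1=\sin\theta\,b^1$, $f^2=\sin\theta\,a^2$ and $f^3=g\,a^3$ have coefficients $f^i_j\in\D^L$ that are supported in $Q$ and do not depend on $\epsilon$.

\emph{The new tuple.} By \eqref{pull}, applying $S_{i_n}\cdots S_{i_1}$ to a section $f$ replaces $F_f$ by $\sum_jf_j(B^{-j}\zeta-k)$, where $k=k_{i_1}+B^rk_{i_2}+\dots+B^{r(n-1)}k_{i_n}$. On the other side of the Fourier transform, $S_+^n$ therefore multiplies each $\check f_j$ by $\Pi_n(x)$, and $S_+^nS_\pm$ multiplies it by $m_\pm(x)\Pi_n(A^rx)$. Accordingly we put
\begin{gather*}
c_3=\epsilon\sum_{n\ge0}\rho^n\Pi_n,\qquad c_2(x)=m_-(x)c_3(A^rx),\\
c_1(x)=\rho-1-\epsilon\,m_+(x)c_3(A^rx),
\end{gather*}
and define
$$\psi^\epsilon(x)=\psi(x)+\sum_{i=1}^3\sum_jN^j\,\check f^i_j(A^jx)\,c_i(A^jx).$$

By Lemma \ref{riesz}, the series for $c_3$ converges in $L^2(\T^d)$, and for $p<2$ we have $\|c_3\|_p\le\epsilon/(1-\kappa)$. Hence $\|c_i\|_{L^p(\T^d)}=O(\epsilon)$ for $i=1,2,3$. Summing over unit cubes shows that, for $f\in\D$, $\lambda\ge0$ and periodic $c$,
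$$\|e^{\lambda\omega(|x|)}\check f\,c\|_{L^p(\R^d)}\le C(f,\lambda)\|c\|_{L^p(\T^d)},\qquad1\le p\le2 .$$
Thus $\psi^\epsilon\in\Y\cap L^2$, and $\psi^\epsilon\to\psi$ in $\Y$.

The series for $\widehat{\psi^\epsilon}$ converges in $L^2$ and is a finite sum almost everywhere. By \eqref{change}, the columns of $\psi^\epsilon$ are $v^\epsilon$ on $Q$, and they agree with $v$ on the orbits that miss $Q$. So $\psi^\epsilon$ is admissible. Its complementary sections are $q^0$, $q^1\circ\gamma_1^{-1}$, $q^2\circ\gamma_2^{-1}$, and the restrictions of $a^1,a^2$ to $U'\setminus Q$. Any cube in $U\setminus\overline Q$ serves in condition (2) of Definition \ref{admissible}.

Finally, $y^3=a^3$ on $Q_0$. The new complementary sections therefore lie in the span of $a^1$, $a^2$, $v|_Q$ and $a^3|_{Q\setminus Q_0}$. Their total mass is less than $\eta$, which gives $\|\psi^\epsilon\|_2^2>L-\eta$.
\end{proof}

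\begin{theorem}
\label{main}
Let $A$ be an expansive integer matrix, let $L\ge1$, and let $\omega$ be a weight with $\int_1^\infty\omega(t)t^{-2}dt<\infty$. The orthonormal wavelets with $L$ generators that satisfy
$$e^{\omega(|x|)}\psi\in L^p(\R^d)\quad\text{for all }1\le p<2$$
form a nonempty dense subset of $\W$.
\end{theorem}
\begin{proof}
Let $\mathcal X$ be the closure in $\Y$ of the set of admissible tuples. It is a nonempty, completely metrizable space. By Fatou's lemma $\|\psi\|_2^2\le L$ on $\mathcal X$, so convergence in $\mathcal X$ implies weak convergence in $L^2$. Hence $\|\psi\|_2^2$ and the sums
$$J_f(\psi)=\sum_{j,k,l}|\langle f,D^jT_k\psi_l\rangle|^2,\qquad f\in L^2(\R^d),$$
are lower semicontinuous on $\mathcal X$. Since $J_f=\|f\|_2^2$ on admissible tuples, we have $J_f\le\|f\|_2^2$ on $\mathcal X$.

Let $f$ range over a countable dense subset of $L^2$, and $n$ over the positive integers. The sets $\{J_f>\|f\|_2^2-1/n\}$ are open and dense in $\mathcal X$. By Proposition \ref{key}, so are the sets $\{\|\psi\|_2^2>L-1/n\}$. A tuple lying in all of these sets is a Parseval wavelet with $\|\psi\|_2^2=L$. Baire's theorem now shows that $\W\cap\mathcal X$ is dense in $\mathcal X$.

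In particular, each admissible $\psi^0$ is a weak $L^2$ limit of wavelets $\psi^n\in\W\cap\Y$, and then $\|\psi^n-\psi^0\|_2^2\to L-\|\psi^0\|_2^2$. This number is small when $\psi^0$ is close to a member of $\W$. Proposition \ref{approx} completes the proof.
\end{proof}

\begin{corollary}
\label{single}
For every expansive integer matrix there is a single orthonormal wavelet with $e^{\sqrt{|x|}}\psi\in L^1(\R^d)$. Its Fourier transform is $C^\infty$, and it vanishes at infinity together with all its derivatives. If $N\ge3$, $1\le p<2$ and $\omega$ is any weight, then a single wavelet with $e^{\omega(|x|)}\psi\in L^p$ exists if and only if $\int_1^\infty\omega(t)t^{-2}dt<\infty$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{main} with $L=1$. For the converse use Proposition \ref{quasi}, noting that by Lemma \ref{trace} a single wavelet cannot be an MRA wavelet when $N\ge3$.
\end{proof}

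\begin{example}
The theorem also gives non-MRA wavelets when $N=2$. By \cite{brs}, $M(\xi)=\sum_{j\ge1}\sum_k|\widehat\psi(B^j(\xi+k))|^2$, so $\psi\mapsto\sqrt M$ is continuous from $\W$ to $L^2(\T^d)$. The non-MRA wavelets therefore form an open subset of $\W$. For instance, the Journ\'e wavelet for dilation by $2$ in $L^2(\R)$ is a limit of integrable non-MRA wavelets with $C^\infty$ Fourier transforms.
\end{example}

\begin{remark}
These examples are necessarily rough. Suppose $|x|^n\psi\in L^1$ for all $n$, and $\psi\in L^q$ for some $q>2$. H\"older's inequality then gives $\int|x||\psi|^2<\infty$. So by Theorem \ref{moment}, a non-MRA wavelet in $\Y$ lies in no $L^q$ with $q>2$.
\end{remark}

\section{Wavelets with fractional moments, and smooth wavelets with smooth Fourier transforms}
\label{further}

Two more density theorems follow from Proposition \ref{approx} by a simpler procedure. Let $\psi^0$ be one of the admissible tuples constructed there, with columns $v$ and cube $U$. Merge its complementary sections into one smooth section $a$ over a nonempty open set $E\subset U$.

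An \emph{exchange} replaces the pair $(v,a)$ on the domain of $a$ by
$$(\cos\theta\,v+\sin\theta\,a,\ \ \sin\theta\,v-\cos\theta\,a).$$
It is \emph{sharp} if $\theta\equiv\pi/2$, and \emph{smooth} if $\theta\in\D$ is real and supported in that domain. A smooth exchange adds a member of $\D^L$ to the Fourier transform, and it preserves admissibility with the same cube $U$.

Suppose that $\gamma,\gamma'\in\Gamma_+$ map $U$ to disjoint subsets of $U$. A \emph{chain} consists of pulling the complementary section back by $\gamma'$ and exchanging, and then repeatedly pulling it back by $\gamma$ and exchanging. The exchanges take place on the disjoint sets $E_n=\gamma^n\gamma'E$, $n\ge0$. Their union $E_\infty$ satisfies
\begin{equation}
\label{union}
|E_\infty|\le|E|\le\mass(a).
\end{equation}
By taking $\gamma'$ of large order we can arrange that $\mass(v|_{E_\infty})\le\mass(a)$.

\begin{theorem}
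\label{fractional}
The wavelets with $\int|x|^s|\psi|^2dx<\infty$ for all $0\le s<1$ are dense in $\W$.
\end{theorem}
\begin{proof}
With $\gamma'$ as just described, perform an infinite chain of sharp exchanges. The new columns are $a\circ\gamma'^{-1}$ on $E_0$, and $v\circ\gamma^{-1}$ on $E_n$ for $n\ge1$. Together with the unchanged columns they exhaust the original basis of $\K$. They are therefore the columns of a wavelet $\psi$, given by
$$\widehat\psi=\widehat{\psi^0}+F_{a\circ\gamma'^{-1}}+F_{(v|_{E_\infty})\circ\gamma^{-1}}-F_{v|_{E_\infty}} .$$
We have $\|\psi-\psi^0\|_2^2\le9\mass(a)=9(L-\|\psi^0\|_2^2)$, so the wavelets obtained in this way are dense.

The function $\widehat\psi-\widehat{\psi^0}$ is a finite sum of $C_c^\infty$ functions multiplied by characteristic functions of affine images of $E$ or $E_\infty$. Each $E_n$ is a union of a fixed number of convex sets of bounded diameter. So for small $t$,
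$$|E_\infty\triangle(E_\infty+t)|\le C\sum_{n\ge0}\min(|t|,2^{-n})=O\big(|t|\log(1/|t|)\big).$$
The same bound follows for $\|\widehat\psi(\cdot+t)-\widehat\psi\|_2^2$. For $0<s<1$, the integral $\int|x|^s|\psi|^2dx$ is a constant multiple of $\int\|\widehat\psi(\cdot+t)-\widehat\psi\|_2^2\,|t|^{-d-s}dt$, which is finite.
\end{proof}

\begin{theorem}
\label{smooth}
The wavelets $\psi$ that belong to every Sobolev space $H^s(\R^d)$ and satisfy $\widehat\psi\in C^\infty(\R^d)$ are dense in $\W$.
\end{theorem}
\begin{proof}
Say that a section $f$ over a subset of $U$ has \emph{depth at least $q$} if $f_j=0$ for $j<q$. For such a section, $F_f$ vanishes on any given compact set once $q$ is large. Put
$$\|f\|_{(q)}^2=\sum_je^{2qj}N^j\int|f_j|^2 .$$
Pulling back by a map of order $r$ increases the depth by $r$ and multiplies this norm by $e^{qr}$. For each $s$ we have $\|(1+|\zeta|)^sF_f\|_2\le C_s\|f\|_{(q)}$ for all large $q$.

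We proceed in stages $q=0,1,2,\dots$. At the start of stage $q$ we have
\begin{itemize}
\item an admissible tuple $\psi^q$, with columns $v^q$ and a single complementary section $a^q$ over an open subset of $U$;
\item a cube $U_q\subset U$ on which $v^q$ has depth at least $q$;
\item maps $\gamma_q,\gamma_q'$ of order greater than $q$ that send $U$ to disjoint subsets of $U_q$.
\end{itemize}
The stage will be a finite chain of smooth exchanges using these maps. Then $v^{q+1}-v^q$ is a section over $U_q$ of depth at least $q$.

Consider for the moment a chain that stops at $E_n$, with $n\ge1$, and in which every exchange after the first is sharp. Put $f=a^q\circ\gamma_q'^{-1}$ and $f'=v^q|_{E_\infty}$. The change in the columns is a combination of $f$, $f'$ and their pullbacks by $\gamma_q$, with scalar coefficients bounded by $1$. By \eqref{union}, its $(q)$-norm is at most $C_q\|a^q\|_{(q)}$, where $C_q\ge1$ depends only on $q$, $\gamma_q$, $\gamma_q'$ and $v^q|_{U_q}$. With $U_0=U$ and $\gamma_0'$ of large order, we may take $C_0=4$. The complementary section left at the end is $v^q|_{E_n}$, whose $(q+1)$-norm tends to $0$ as $n\to\infty$.

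Fix $\eta>0$, and make the choices in the following order. Let the first exchange be smooth, with $\theta=\pi/2$ on some cube $U_{q+1}\subset E_0$. The new columns on $U_{q+1}$ have depth at least $q+1$, and the rest of the chain does not alter them. Choose $\gamma_{q+1}$ and $\gamma_{q+1}'$; this determines $C_{q+1}$. Next choose $n$ large. Finally, replace the sharp exchanges by smooth ones whose angles are close to $\pi/2$ in measure. In this way we achieve
$$\|v^{q+1}-v^q\|_{(q)}\le2C_q\|a^q\|_{(q)},\qquad C_{q+1}\|a^{q+1}\|_{(q+1)}\le2^{-q-1}\eta .$$

The tuples $\psi^q$ converge in every $H^s$ to a tuple $\psi$, with $\|\psi\|_2^2=L$ and
$$\|\psi-\psi^0\|_2\le8(L-\|\psi^0\|_2^2)^{1/2}+2\eta.$$
Their Fourier transforms are smooth, and the sequence is eventually constant on each compact set. So $\widehat\psi\in C^\infty$. Since $\sum_q|U_q|<\infty$, almost every column is changed only finitely often. The columns of $\psi$ are thus orthonormal, and $\psi\in\W$ by Lemma \ref{columns}. Density follows from Proposition \ref{approx}.
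\end{proof}

For power weights, Theorems \ref{moment}, \ref{main} and \ref{fractional} combine into the following dichotomy.

\begin{corollary}
Let $1\le p\le2$ and $s\ge0$. If $p<2$ or $s<1/2$, the wavelets with $|x|^s\psi\in L^p(\R^d)$ are dense in $\W$. If $p=2$ and $s\ge1/2$, all of them are MRA wavelets. In particular, for $N\ge3$ a single wavelet with $|x|^s\psi\in L^p$ exists if and only if $p<2$ or $s<1/2$.
\end{corollary}

\begin{remark}
Theorem \ref{smooth} gives non-MRA orthonormal wavelets with both $\psi$ and $\widehat\psi$ in $C^\infty$, but it does not make them integrable. We have not decided whether a non-MRA wavelet can be both continuous and integrable. The density theorems are proved here only for $\R^d$, whereas Theorem \ref{moment} also covers inflated fractal sets.
\end{remark}

\end{document}
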